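# Complemented subspaces of $L_p$ without unconditional bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<\infty$, $p\ne2$, we construct a continuum of mutually non-isomorphic complemented subspaces of $L_p$, none of which has an unconditional basis or is isomorphic to a Banach lattice. All of them are uniformly homeomorphic to $\ell_p\oplus\ell_2$, so $\ell_p\oplus\ell_2$ is not determined by its uniform structure. For $p>2$ they embed linearly into $\ell_p\oplus\ell_2$.

## 1. Introduction

For $1<p<\infty$, $p\neq2$, the separable $\mathcal L_p$ spaces are, up to isomorphism, the non-Hilbertian complemented subspaces of $L_p$. We answer three old questions about them which, to our knowledge, have remained open.

**Does every separable $\mathcal L_p$ space have an unconditional basis?** Johnson, Rosenthal and Zippin [JRZ] proved that it has a Schauder basis. For $p>2$, Johnson and Odell [JO] proved that an $\mathcal L_p$ subspace of $\ell_p\oplus\ell_2$ with an unconditional basis is isomorphic to $\ell_p$, $\ell_p\oplus\ell_2$ or Rosenthal's space $X_p$. Haydon, Odell and Schlumprecht [HOS] proved that a subspace of $L_p$, $p>2$, either embeds into $\ell_p\oplus\ell_2$ or contains $\ell_p(\ell_2)$. They record the unconditional basis question, and call the removal of that hypothesis from the Johnson–Odell classification "the main open problem for small $\mathcal L_p$ spaces" [HOS, §8].

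**Are there continuum many separable $\mathcal L_p$ spaces?** Schechtman [S] constructed infinitely many, and Bourgain, Rosenthal and Schechtman [BRS] constructed $\aleph_1$. See [KMS] for a recent account.

**Is $\ell_p\oplus\ell_2$ determined by its uniform structure?** This holds for $\ell_p$, and for $\ell_p\oplus\ell_q$ with $p,q\in(1,\infty)\setminus\{2\}$, by work of Johnson, Lindenstrauss and Schechtman [JLS] and Kalton and Randrianarivony [KR]. The remaining case is the first question of [GLZ, Problem 1].

**Theorem 1.** *Let $1<p<\infty$, $p\ne2$. There are Banach spaces $Y_A$, indexed by the infinite sets $A\subset\mathbb N$, each isomorphic to a complemented subspace of $X_p$ and hence of $L_p$, with the following properties.*

1. *No $Y_A$ has an unconditional basis. No $Y_A$ is isomorphic to a Banach lattice.*
2. *$Y_A$ is isomorphic to a complemented subspace of $Y_B$ if and only if $A\setminus B$ is finite. In particular, there are $2^{\aleph_0}$ isomorphism classes among the $Y_A$.*
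3. *Every $Y_A$ is uniformly homeomorphic to $\ell_p\oplus\ell_2$.*

*If $p>2$, every $Y_A$ embeds isomorphically into $\ell_p\oplus\ell_2$.*

So the answers are no, yes and no. Part (a) of the final problem of [HOS] also has a negative answer. We do not address its part (b), on subspaces of $\ell_p\oplus\ell_2$ for $p<2$.

### Conventions and standard tools

Scalars are real. From now on $2<p<\infty$, $q=p/(p-1)$ and $\kappa=p/2-1$. The examples for the exponent $q$ will be the duals $Y_A^*$; recall that $X_q=X_p^*$. Constants $C$, and those implicit in $\lesssim$ and $\approx$, depend only on $p$. Hilbert norms are written $|\cdot|$.

Besides the inequalities of Khintchine and Doob and Riesz–Thorin interpolation, we use the following results (see [AK, LT] where no other source is given).

* **Stein [St].** For a chain of $\sigma$-algebras $\mathcal F_l$, we have $\|(\sum\mathbb E[f_l|\mathcal F_l]^2)^{1/2}\|_p\lesssim\|(\sum f_l^2)^{1/2}\|_p$.
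* **Rosenthal [R].** If $\mu$ consists of countably many atoms of mass at most 1, then $L_p(\mu)\cap L_2(\mu)$ is isomorphic to a complemented subspace of $X_p$. Also $X_p\cong X_p\oplus\ell_p$ is isomorphic to a complemented subspace of $L_p$.
* **Kadets–Pełczyński.** Every non-Hilbertian closed subspace of $L_p$ contains a complemented copy of $\ell_p$.
* **Pitt.** Every operator from a subspace of $\ell_p$ to a Hilbert space is compact.
* **Maurey.** An operator $u$ from a subspace of a type 2 space $X$ into a Hilbert space extends to $X$ with norm at most $T_2(X)\|u\|$.
* **Pełczyński.** If $W$ is finite dimensional and $K$-isomorphic to a $K$-complemented subspace of $L_r$, then $W\oplus\ell_r$ is $C(K,r)$-isomorphic to $\ell_r$.

### The building blocks

Everything follows from a finite-dimensional statement.

**Proposition 2.** *For every $\delta\in(0,1)$ and $d\in\mathbb N$ there are a finite probability space $\Omega$, subspaces $H\subset E\subset L_p(\Omega)$ with $\dim H\ge d$, and a linear map $T:E\to E$ as follows. Give $E$ the $L_p$ norm and $H$ the $L_2$ norm, and let $P$ and $Q$ be the orthogonal projections onto $E$ and $H$.*

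* *(a) $\|P\|_{L_p\to L_p}\le C$.*
* *(b) For $x\in E$: $\|Tx\|_p\le C\|x\|_p$, $\;QTx=Qx$, and $\|Tx-Qx\|_2\le\delta\|x\|_2$.*
* *(c) If $F\subset H$ and $\dim F\le d$, there is a linear $R:F\to E$ with $QR=I_F$ and $\|R\|\le C$.*
* *(d) Every linear $R:H\to E$ satisfies $|\operatorname{tr}QR|\le\delta\|R\|\dim H$.*

By (c) and (d), $Q:E\to H$ is a uniformly open map with no good linear right inverse. We glue these maps into a non-split extension of $\ell_2$ by a subspace of $\ell_p$. Property (b) makes this extension complemented in $L_p$, while an unconditional basis would force it to split.

## 2. Tree spaces

Let $L$ be a finite set, let $\mathcal P_0=\{L\},\mathcal P_1,\dots,\mathcal P_k$ be successively finer partitions of $L$, and let $1=w_0\le\dots\le w_k$. Write $v_j(l)$ for the cell of $\mathcal P_j$ containing $l$. For $a\in\mathbb R^L$ put
$$W_j(l)=w_j\sum_{m\in v_j(l)}a_m^2 .$$

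**Lemma 3.** *There is an orthonormal system $(\xi_l)_{l\in L}$ on a finite probability space such that the orthogonal projection onto its span has $L_p$ norm at most $C$, and for all $a$,*
$$\sum_la_l^2\max_jW_j(l)^\kappa\ \lesssim\ \Big\|\sum_la_l\xi_l\Big\|_p^p\ \lesssim\ \sum_la_l^2\Big(\sum_jW_j(l)\Big)^\kappa .$$

It is essential that the constants do not depend on $k$. The complementation argument comes from [BRS], and the norm estimate is a variant of Wolff's inequality in potential theory.

*Proof.* The pairs $(j,v)$ with $v\in\mathcal P_j$ form a rooted tree. Declare each node of level $j\ge1$ open with probability $w_{j-1}/w_j$, independently. Let $\chi_j(l)$ be the indicator that $(i,v_i(l))$ is open for all $1\le i\le j$. Its mean is $1/w_j$. With further independent random signs $\epsilon_l$, put $\xi_l=\epsilon_l\sqrt{w_k}\,\chi_k(l)$.

*Complementation.* Given $f$, let $f_l=\mathbb E_\epsilon(f\epsilon_l)$. By Bessel's and Jensen's inequalities, $\|(\sum f_l^2)^{1/2}\|_p\le\|f\|_p$. The orthogonal projection of $f$ is
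$$\sum_l\epsilon_l\,\chi_k(l)\,\mathbb E[f_l|\mathcal G_l],$$
where $\mathcal G_l$ is generated by the states of the nodes on the branch of $l$.

List the nodes in depth-first order, once from left to right and once from right to left. The nodes that occur no later than $(k,v_k(l))$ in both lists are exactly those on the branch of $l$. By independence, $\mathbb E[\,\cdot\,|\mathcal G_l]$ is therefore a product of two conditional expectations, one from each of two fixed filtrations. Khintchine's inequality and two applications of Stein's inequality bound the projection.

*Lower estimate.* The variables $Z_j=w_j\sum_la_l^2\chi_j(l)$ form a martingale, and $\|\sum a_l\xi_l\|_p^p\approx\mathbb EZ_k^{1+\kappa}$. If $\chi_k(l)=1$, then $Z_j\ge W_j(l)$ for all $j$. So Doob's inequality gives
$$\sum_la_l^2\max_jW_j(l)^\kappa\le\mathbb E\big[Z_k\max_jZ_j^\kappa\big]\lesssim\mathbb EZ_k^{1+\kappa}.$$

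*Upper estimate.* Put $V(l)=\sum_jW_j(l)$, and $Z(B)=w_k\sum_{l\in B}a_l^2\chi_k(l)$ for $B\subset L$. Condition on $\chi_k(l_1)=\dots=\chi_k(l_i)=1$. The conditional mean of $w_k\chi_k(m)$ is $w_j$, where $j$ is the largest index with $m\in v_j(l_1)\cup\dots\cup v_j(l_i)$. So the conditional mean of $Z(L)$ is at most $V(l_1)+\dots+V(l_i)$.

Fix an integer $s>1+\kappa$ and expand $\mathbb EZ(B)^s$ as a sum over $l_1,\dots,l_s$. At the cost of a factor $s$, we may restrict to tuples in which $V(l_1)$ is largest. Summing successively over $l_s,\dots,l_2$ gives
$$\mathbb EZ(B)^s\le s!\sum_{l\in B}a_l^2V(l)^{s-1}.$$
Splitting $L$ according to whether $V(l)\le t$, we obtain
$$\mathbb P(Z_k>2t)\le s!\,t^{-s}\sum_{V(l)\le t}a_l^2V(l)^{s-1}+t^{-1}\sum_{V(l)>t}a_l^2 .$$
Multiply by $t^\kappa$ and integrate over $t>0$. ∎

## 3. Proof of Proposition 2

There are three parameters, chosen in this order: a large integer $k$, a small $\rho\in(0,1/4)$, and a large integer $n$. We put $\varepsilon=5\rho^{1/p}$ and require
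$$2\sqrt\rho\le\delta,\qquad k^{p/2}\varepsilon^2\le1. \tag{1}$$
The integer $k$ will depend only on $p$ and $\delta$. In this section $o(1)$ refers to $n\to\infty$.

### 3.1. Random product bases

Let $(e^0_0,e^0_1)$ be the standard basis of $\mathbb R^2$, and let $(e^1_0,e^1_1)$ be its rotation by $\pi/4$. For $t>0$ put
$$\beta(t)=\max_{|z|=1}\Big(\frac12\sum_{a,\sigma\in\{0,1\}}|\langle z,e^a_\sigma\rangle|^{2+2t}\Big)^{1/t}.$$
The quantity maximized is the $L_t$ norm of $\langle z,e^a_\sigma\rangle^2$ for the probability weights $\frac12\langle z,e^a_\sigma\rangle^2$. The nonzero values of $\langle z,e^a_\sigma\rangle^2$ are never all equal. Hence $\beta\le1$ is strictly increasing. Set
$$\gamma=1/\beta(\kappa)\ge1,\qquad\theta=\gamma\,\beta(\kappa/2)<1 .$$

Let $H=(\mathbb R^2)^{\otimes n}$. Each $\alpha\in\{0,1\}^n$ gives an orthonormal basis $e^\alpha_\sigma=\bigotimes_ie^{\alpha_i}_{\sigma_i}$, indexed by $\sigma\in\{0,1\}^n$. We take $\alpha$ uniformly at random.

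For $I\subset[n]$ and $v\in\{0,1\}^I$, let $\Pi^\alpha_v$ be the orthogonal projection onto the span of $\{e^\alpha_\sigma:\sigma|_I=v\}$. It depends on $\alpha$ only through $\alpha|_I$. For $h\in H$,
$$\mathbb E_\alpha\sum_{v\in\{0,1\}^I}|\Pi^\alpha_vh|^{2+2t}\le\beta(t)^{t|I|}\,|h|^{2+2t}. \tag{2}$$
For $|I|=1$, write $h=\sum_mz_m\otimes g_m$ with the $g_m$ orthonormal in the other tensor factors. Then the squared norms of the projections are $\sum_m\langle z_m,e^a_\sigma\rangle^2$, and (2) follows from the triangle inequality in $L_{1+t}$. The general case follows by induction.

For $f:\{0,1\}^n\to H$ define
$$[f]_I=\Big(\gamma^{\kappa|I|}\,\mathbb E_\alpha\sum_{v\in\{0,1\}^I}|\Pi^\alpha_vf(\alpha)|^p\Big)^{1/p}.$$
Let $M_S$ denote conditional expectation given $\alpha|_S$. Then
$$[M_Sf]_I\le[M_Sf]_{S\cap I}\le[f]_{S\cap I}. \tag{3}$$
The first inequality is (2) with $t=\kappa$, applied in the coordinates $I\setminus S$, on which $M_Sf$ does not depend. The second is Jensen's inequality.

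Next, let $S$ be a random set that contains each coordinate with probability at most $\rho$. For any family of Hilbert-valued functions $f_S$ on a discrete cube,
$$\|\mathbb E_S(M_S-M_\emptyset)f_S\|_p\le2\rho^{1/p}\big(\mathbb E_S\|f_S\|_p^p\big)^{1/p}. \tag{4}$$
Indeed, the Walsh expansion gives $\mathbb E_S\|(M_S-M_\emptyset)g\|_2^2\le\rho\|g\|_2^2$. By duality, the operator in (4) has $L_2$ norm at most $\sqrt\rho$. Its $L_\infty$ norm is at most 2, and we interpolate.

### 3.2. The space $E$ and the operator $T$

Let $\mu$ be the probability on $\{1,\dots,k\}$ with $\mu(j)$ proportional to $\rho^{k-j}$. Note that $\mu(k)\ge1-\rho$. Let $\tau=(\tau_1,\dots,\tau_n)$ have law $\mu^n$, independently of $\alpha$, and put
$$I_j=I_j(\tau)=\{i:\tau_i\le j\}.$$
Thus $\emptyset=I_0\subset I_1\subset\dots\subset I_k=[n]$.

Let $E$ be the space of all $H$-valued functions $x(\tau,\alpha)$, and write $x_\tau=x(\tau,\cdot)$. Identify $H$ with the constant functions.

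For each $\tau$, apply Lemma 3 with $L=\{0,1\}^n$, with $\mathcal P_j$ the partition according to $\sigma|_{I_j}$, and with
$$w_j=2^j\gamma^{|I_j|}.$$
This gives a system $(\xi^\tau_\sigma)$. Identify $x\in E$ with the scalar function
$$\sum_\sigma\langle x(\tau,\alpha),e^\alpha_\sigma\rangle\,\xi^\tau_\sigma$$
on the probability space $\Omega$ obtained by choosing first $(\tau,\alpha)$ and then a point of the space carrying $(\xi^\tau_\sigma)$. Then $\|x\|_2^2=\mathbb E|x(\tau,\alpha)|^2$ and $Qx=\mathbb E\,x(\tau,\alpha)$. Lemma 3, applied for each $(\tau,\alpha)$, gives **(a)**.

Let $\nu_x$ be the measure on triples $(\tau,\alpha,\sigma)$ with masses $\mathbb P(\tau,\alpha)\langle x(\tau,\alpha),e^\alpha_\sigma\rangle^2$. Put
$$W_j^x(\tau,\alpha,\sigma)=w_j\,\big|\Pi^\alpha_{\sigma|_{I_j}}x(\tau,\alpha)\big|^2,\qquad N_j(x)=\big(\mathbb E_\tau[x_\tau]_{I_j(\tau)}^p\big)^{1/p}.$$
The definitions and Lemma 3 give
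$$\int(W_j^x)^\kappa\,d\nu_x=2^{j\kappa}N_j(x)^p, \tag{5}$$
$$\mathcal W(x):=\int\max_j(W_j^x)^\kappa\,d\nu_x\ \lesssim\ \|x\|_p^p\ \lesssim\ \int\Big(\sum_jW_j^x\Big)^\kappa d\nu_x . \tag{6}$$

Given $\tau$, form a random set $S$ by including each $i$ with $\tau_i\ge2$ independently with probability $\rho$. Put $\tau^S_i=\tau_i-1$ for $i\in S$, and $\tau^S_i=k$ otherwise. Since $\mu(j-1)=\rho\mu(j)$, the vector $\tau^S$ again has law $\mu^n$. Moreover,
$$I_{j-1}(\tau^S)=S\cap I_j(\tau)\qquad(1\le j\le k). \tag{7}$$
Define
$$(Tx)_\tau=\mathbb E_S\,M_S\,x_{\tau^S}.$$
We use the same formula for scalar functions.

This operator is the $n$-fold tensor power of the mean-preserving Markov operator
$$Kf(j,a)=m+\rho\,1_{\{j\ge2\}}\big(f(j-1,a)-m\big),\qquad m=\tfrac12\big(f(k,0)+f(k,1)\big).$$
Since $m^2\mu(k)\le\|f\|_2^2$ and $\mu(k)\ge1/2$,
$$\|Kf-m\|_2=\sqrt\rho\,\|1_{\{j<k\}}(f-m)\|_2\le2\sqrt\rho\,\|f\|_2.$$
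So $K$ is the orthogonal sum of the identity on constants and an operator of norm at most $2\sqrt\rho<1$. The same holds for its tensor powers. Therefore
$$QT=Q,\qquad\|Tx-Qx\|_2\le2\sqrt\rho\,\|x\|_2 .$$
By (1), these are the last two assertions of (b). Interpolation with $L_\infty$ also gives, for scalar functions $a(\tau)$,
$$\|Ta-\mathbb Ea\|_p\le2\rho^{1/p}\|a\|_p. \tag{8}$$

Finally, (3) and (7) give, for $1\le j\le k$,
$$[(Tx)_\tau]_{I_j(\tau)}\le(Ta)(\tau),\qquad\text{where }a(\tau)=[x_\tau]_{I_{j-1}(\tau)}. \tag{9}$$
Markov operators that preserve the mean are $L_p$ contractions. Hence
$$N_0(Tx)\le N_0(x),\qquad N_j(Tx)\le N_{j-1}(x)\quad(1\le j\le k). \tag{10}$$

Thus $T$ shifts the levels by one, and consecutive weights in (5) have bounded ratio. To deduce that $T$ is bounded, we must bridge the gap between the maximum and the sum in (6).

### 3.3. Sparse sets

A set $D$ of triples $(\tau,\alpha,\sigma)$ acts on $E$ by a projection $1_D$, which keeps the coefficients $\langle x(\tau,\alpha),e^\alpha_\sigma\rangle$ indexed by $D$. This projection is contractive for each $N_j$.

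Fix $\Lambda\ge1$, independent of $n$. Call $D$ *$j$-sparse* if $D=\bigcup_{j<i\le k}D_i$, where for each $(\tau,\alpha)$ the section of $D_i$ is a union of cells of $\mathcal P_i$, with at most $\Lambda\gamma^{|I_i\setminus I_j|}$ of them in each cell of $\mathcal P_j$.

**Lemma 4.** *For all sufficiently large $n$, all $1\le j\le k$ and all $x\in E$:*

* *(i) $N_j(1_DTx)\le\varepsilon N_{j-1}(x)$ whenever $D$ is $j$-sparse;*
* *(ii) $N_j(T1_Dx)\le\varepsilon N_{j-1}(x)$ whenever $D$ is $(j-1)$-sparse.*

*Moreover, $\|1_Dh\|_2\le o(1)|h|$, uniformly over $h\in H$ and $0$-sparse sets $D$.*

*Proof.* Let $\mathcal B$ be the set of $\tau$ for which $|I_i\setminus I_{i-1}|<\sqrt n$ for some $1\le i\le k$. By the law of large numbers, $\mathbb P(\mathcal B)=o(1)$.

*Step 1: averages have little mass on sparse sets.* Let $0\le j\le k$ and let $D$ be $j$-sparse. Fix $\tau\notin\mathcal B$ and put $I=I_j$. Fix also $\alpha|_I$ and $v\in\{0,1\}^I$, and take $g$ in the range of $\Pi^\alpha_v$.

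For $i>j$ put $J=I_i\setminus I$. Then $|1_{D_i}g|^2$ is a sum of at most $\Lambda\gamma^{|J|}$ of the numbers $|\Pi^\alpha_ug|^2$, $u\in\{0,1\}^J$. Hölder's inequality and (2), with $t=\kappa/2$, give
$$\mathbb E_{\alpha|_{I^c}}|1_{D_i}g|^2\le(\Lambda\theta^{|J|})^{t/(1+t)}|g|^2 .$$
Since $|J|\ge\sqrt n$, summing over $i$ yields $\mathbb E_{\alpha|_{I^c}}|1_Dg|^2\le\eta^2|g|^2$ with $\eta=o(1)$. The case $j=0$, together with $\mathbb P(\mathcal B)=o(1)$, proves the last assertion of the lemma.

Since $|1_Dg|\le|g|$, we also have $\mathbb E|1_Dg|^p\le\eta^2|g|^p$. By duality, every function $f$ of $\alpha|_{I^c}$ with values in the range of $\Pi^\alpha_v$ satisfies
$$|\mathbb E\,1_Df|\le\eta(\mathbb E|f|^2)^{1/2}\le\eta(\mathbb E|f|^p)^{1/p}.$$
Summing $p$-th powers over $v$ and averaging over $\alpha|_I$, we get
$$[1_DM_If]_I\le o(1)[f]_I,\qquad[M_I1_Df]_I\le o(1)[f]_I \tag{11}$$
for all $f:\{0,1\}^n\to H$.

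*Step 2: $T$ is close to an average.* Define $(\mathcal M_jx)_\tau=M_{I_j(\tau)}x_\tau$. For $j\ge1$, (7) shows that $\mathcal M_jT=T\mathcal M_{j-1}$. Call this operator $T_j$. We claim that
$$N_j(Tx-T_jx)\le2\rho^{1/p}N_{j-1}(x). \tag{12}$$

Fix $\tau$, put $I=I_j(\tau)$, and split $S$ into the independent sets $S'=S\cap I$ and $S''=S\setminus I$. Then $(Tx-T_jx)_\tau=\mathbb E_{S'}\,g_{S'}$, where
$$g_{S'}=\mathbb E_{S''}(M_{S'\cup S''}-M_{S'})\,x_{\tau^S}.$$
This function does not depend on $\alpha|_{I\setminus S'}$, so $[g_{S'}]_I\le[g_{S'}]_{S'}$ by (3).

Now fix $\alpha|_{S'}$ and $v\in\{0,1\}^{S'}$, and apply (4) in the remaining coordinates to the functions $\Pi^\alpha_vx_{\tau^S}$. This gives
$$[g_{S'}]_{S'}^p\le2^p\rho\;\mathbb E_{S''}[x_{\tau^S}]_{S'}^p .$$
Since $S'=I_{j-1}(\tau^S)$ and $\tau^S$ has the law of $\tau$, averaging over $S'$ and $\tau$ proves (12).

*Step 3: conclusion.* By (8), (9) and Hölder's inequality, both $1_{\mathcal B}T$ and $T1_{\mathcal B}$ have norm at most $2\rho^{1/p}+o(1)$ from $N_{j-1}$ to $N_j$. Write
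$$1_DT=1_D1_{\mathcal B}T+1_D1_{\mathcal B^c}(T-T_j)+1_{\mathcal B^c}1_D\mathcal M_jT,$$
$$T1_D=T1_{\mathcal B}1_D+(T-T_j)1_{\mathcal B^c}1_D+T\mathcal M_{j-1}1_{\mathcal B^c}1_D .$$
Under the hypotheses of (i) and (ii) respectively, (10)–(12) bound each right side by $4\rho^{1/p}+o(1)$. This is at most $\varepsilon$ for large $n$. ∎

### 3.4. $T$ is bounded

For $x\in E$ put
$$D_j^x=\{W_i^x>\tfrac12W_j^x\text{ for some }i>j\},$$
and let $G_j^x$ be its complement. Inside a cell of $\mathcal P_j$, at most $2w_i/w_j$ cells of $\mathcal P_i$ satisfy $W_i^x>\frac12W_j^x$. So $D_j^x$ is $j$-sparse with $\Lambda=2^{k+1}$.

At a fixed point, list the indices $j$ for which the point lies in $G_j^x$. The corresponding values $W_j^x$ decrease at least geometrically. Hence
$$\sum_j1_{G_j^x}W_j^x\le2\max_jW_j^x,\qquad\sum_j1_{G_j^x}(W_j^x)^\kappa\lesssim\max_j(W_j^x)^\kappa. \tag{13}$$

Let $y=Tx$. For $j\ge1$, (10) and Lemma 4(ii) give
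$$N_j(y)\le N_{j-1}(1_{G^x_{j-1}}x)+\varepsilon N_{j-1}(x).$$
Deleting coefficients decreases each $W_j$, so
$$2^{j\kappa}N_j(1_{G_j^x}x)^p\le\int_{G_j^x}(W_j^x)^\kappa\,d\nu_x.$$
Using (5), (13), (1) and $N_0(y)\le N_0(x)$, we obtain
$$\mathcal W(y)\le\sum_{j=0}^k2^{j\kappa}N_j(y)^p\lesssim(1+k\varepsilon^p)\,\mathcal W(x)\lesssim\mathcal W(x).$$

For $j\ge1$, Hölder's inequality, Lemma 4(i) and (10) give
$$\int_{D_j^y}(W_j^y)^\kappa\,d\nu_y\le2^{j\kappa}N_j(1_{D_j^y}y)^2\,N_j(y)^{p-2}\le2^\kappa\varepsilon^2\,\mathcal W(x).$$
By (13), $\sum_jW_j^y\le3\max_jW_j^y+\sum_{j\ge1}1_{D_j^y}W_j^y$. So (6) and (1) yield
$$\|y\|_p^p\lesssim\mathcal W(y)+k^{\kappa+1}\varepsilon^2\,\mathcal W(x)\lesssim\mathcal W(x)\lesssim\|x\|_p^p .$$
This completes **(b)**.

### 3.5. Small subspaces lift

Let $F\subset H$ have dimension at most $d$. Take a $\frac12$-net $\mathcal N$ in its unit sphere with at most $5^d$ points. The set
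$$D=\bigcup_{h\in\mathcal N}\ \bigcup_{i=1}^k\{W_i^h>1/k\}$$
is $0$-sparse with $\Lambda=5^dk2^k$. Put $R_0h=h-1_Dh$ for $h\in F$.

If $h\in\mathcal N$, then $\sum_jW_j^{R_0h}\le2$ on the support of $\nu_{R_0h}$. Hence $\|R_0h\|_p\le C$ by (6), and so $\|R_0\|\le2C$. By Lemma 4, $\|QR_0-I_F\|=o(1)$, uniformly in $F$.

Apply this to one-dimensional subspaces and iterate. For large $n$, it follows that every $h\in H$ has a preimage under $Q$ in $E$ of norm at most $4C|h|$. Use such preimages to correct $R_0$ on an orthonormal basis of $F$. The correction has norm $o(1)$, and this proves **(c)**. We also take $n$ so large that $2^n\ge d$.

### 3.6. The whole space does not lift

Let $z_0$ attain the maximum defining $\beta(\kappa)$. Let $z$ be its image under a uniformly random symmetry of the octagon $\{\pm e^a_\sigma\}$. Put
$$z^{(a)}=\gamma^\kappa\sum_\sigma|\langle z,e^a_\sigma\rangle|^{p-2}\langle z,e^a_\sigma\rangle\,e^a_\sigma .$$
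The matrix $\mathbb E\,z\otimes z^{(a)}$ commutes with the signed permutations of the basis $(e^a_\sigma)_\sigma$, so it is scalar. By symmetry its trace does not depend on $a$, and the average of the two traces is $(\gamma\beta(\kappa))^\kappa=1$. So the matrix is $\frac12I$.

Take independent copies $z_1,\dots,z_n$ of $z$. Put $h=\bigotimes z_i$ and $h^\alpha=\bigotimes z_i^{(\alpha_i)}$. For every $\alpha$ and every operator $U$ on $H$,
$$\mathbb E_h\langle Uh,h^\alpha\rangle=2^{-n}\operatorname{tr}U .$$
Also $|h|=1$ and $N_k(h)=1$, so Hölder's inequality gives
$$|\mathbb E_{\tau,\alpha}\langle x(\tau,\alpha),h^\alpha\rangle|\le N_k(x)\qquad(x\in E).$$

Given $R:H\to E$, apply the trace identity to each operator $g\mapsto(Rg)(\tau,\alpha)$. The average of these operators is $QR$. By (5) and (6),
$$2^{-n}|\operatorname{tr}QR|\le\mathbb E_hN_k(Rh)\le C\,2^{-k\kappa/p}\|R\| .$$
Choosing $k$ with $C2^{-k\kappa/p}\le\delta$ gives **(d)**. Proposition 2 is proved. ∎

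## 4. The spaces $Y_A$

From now on $n$ indexes a sequence of blocks. Choose $(\Omega_n,E_n,H_n,Q_n,T_n)$ inductively from Proposition 2, with
$$d_n=n\Big(1+\sum_{m<n}\dim H_m\Big),\qquad\delta_n\le2^{-n}.$$
We also take $\delta_n$ so small that Lemma 7 below applies with $\varepsilon=e^{-2n}$.

For infinite $A\subset\mathbb N$, let $Y_A$ be the space of sequences $x=(x_n)_{n\in A}$, $x_n\in E_n$, for which
$$\|x\|=\max\Big\{\Big(\sum\|x_n\|_p^p\Big)^{1/p},\ \Big(\sum|Q_nx_n|^2\Big)^{1/2}\Big\}<\infty .$$
Put $\mathcal E_A=(\sum_{n\in A}E_n)_p$ and $\mathcal H_A=(\sum_{n\in A}H_n)_2$. Then $Y_A$ embeds into $\mathcal E_A\oplus\mathcal H_A$, and hence into $\ell_p\oplus\ell_2$. In particular, it is reflexive and has type 2.

By (c), the map $Q_A=\bigoplus Q_n:Y_A\to\mathcal H_A$ is onto. Its kernel is a subspace of $\ell_p$. **It has no bounded linear right inverse.** Indeed, compressing such an inverse $R$ to the $n$-th block and using (d) would give $1\le\delta_n\|R\|$ for all $n\in A$.

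**Proposition 5.** *$Y_A$ is isomorphic to a complemented subspace of $X_p$.*

*Proof.* Let $\mathcal R_A$ be defined like $Y_A$, with $\|x_n\|_2$ in place of $|Q_nx_n|$. By (a), $\mathcal R_A$ is complemented in $L_p\cap L_2$ over the disjoint union of the $\Omega_n$, and $\mathcal E_A$ is complemented in $\ell_p$. By Rosenthal's theorem, $\mathcal R_A\oplus\mathcal E_A$ is isomorphic to a complemented subspace of $X_p$.

Let $T=\bigoplus T_n$ and consider the maps
$$Y_A\to\mathcal R_A\oplus\mathcal E_A,\quad x\mapsto(Tx,x),$$
$$\mathcal R_A\oplus\mathcal E_A\to Y_A,\quad(y,z)\mapsto y+z-Tz .$$
By (b), $T$ is bounded on $\mathcal E_A$. The first map is bounded because $\|T_nx_n\|_2\le|Q_nx_n|+2^{-n}\|x_n\|_p$. The second is bounded because $|Q_ny_n|\le\|y_n\|_2$ and $Q_n(z_n-T_nz_n)=0$. Their composition is the identity. ∎

Since $Q_A$ has no right inverse, $Y_A$ is not Hilbertian. By the Kadets–Pełczyński theorem,
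$$Y_A\cong Y_A\oplus\ell_p. \tag{14}$$

## 5. Linear structure

We now prove parts 1 and 2 of Theorem 1. By reflexivity, these statements and Proposition 5 pass to the duals, which covers the exponent $q$.

### 5.1. No unconditional basis

The following lemma applies to $Q_A$ and shows that $Y_A$ has no unconditional basis.

**Lemma 6.** *Let $Y$ be a reflexive space of type 2 with an unconditional basis. Let $Q$ be an operator from $Y$ onto a Hilbert space whose kernel $Z$ embeds into $\ell_p$. Then $Q$ has a bounded linear right inverse.*

*Proof.* Assume the basis $(e_i)$ is normalized and 1-unconditional, with coordinate projections $P_J$. Choose $M$ such that each $x$ lies within $M|Qx|$ of a point of $Z$.

Define $\Delta:Y\to\ell_2$ by $\Delta(\sum x_ie_i)=(x_i|Qe_i|)_i$. Then $|\Delta x|^2$ is the average of $|Qx'|^2$ over all sign changes $x'$ of $x$. Thus $\Delta$ is bounded, and each finitely supported $x$ has a sign change $x'$ with $|Qx'|\le|\Delta x|$. Put $\varphi(J)=\|\Delta P_J\|$ and $\eta=1/(2M)$.

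*Claim: if $J_m$ are disjoint nonempty finite sets with $\varphi(J_m)\le\eta$, then $\varphi(J_m)\to0$.*

Choose unit vectors $u_m$ supported in $J_m$ with $|Qu_m|\le|\Delta u_m|=\varphi(J_m)$. Choose $z_m\in Z$ with $\|z_m-u_m\|\le1/2$. Then $|\Delta P_{J_m}z_m|\ge\varphi(J_m)/2$. By Pitt's theorem, $(\Delta z_m)$ is relatively compact in $\ell_2$, so the left side tends to 0. This proves the claim.

Let $J=\{i:|Qe_i|\le\eta/2\}$. Then
$$\varphi(J\cap[N,\infty))\to0\qquad(N\to\infty).$$
Otherwise these numbers all exceed some $a\in(0,\eta/2)$. Adding one index of $J$ to a set increases $\varphi$ by at most $\eta/2$. We could therefore build successive finite sets with $a<\varphi(J_m)\le\eta$, contrary to the claim.

Next, $QP_J$ is compact. Otherwise there is a normalized block sequence $(u_m)$ supported in $J$ with $\inf|Qu_m|>0$. Choose a single sign change operator $U$ with $|QUu_m|\le|\Delta u_m|\to0$. Choose $z_m\in Z$ with $\|z_m-Uu_m\|\to0$. The $z_m$ are weakly null, so $QUz_m\to0$ by Pitt's theorem. Since $U^2=I$, this gives $Qu_m\to0$, a contradiction.

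On the span $Y_1$ of $\{e_i:i\notin J\}$, the operator $\Delta$ gives a lower $\ell_2$ estimate and type 2 gives an upper one. So $Y_1$ is Hilbertian. The operator $Q(I-P_J)$ is a compact perturbation of a surjection, so $QY_1$ is closed and of finite codimension. As $Y_1$ is Hilbertian, $Q$ has a right inverse on $QY_1$. Extend it over a finite-dimensional complement. ∎

### 5.2. No lattice structure

Suppose $Y_A$ is a Banach lattice in an equivalent norm. It is reflexive, hence order continuous. It is therefore the direct sum of an atomic band, whose atoms form an unconditional basis, and an atomless band $Y'$. By §5.1 it suffices to show that $Y'$ is Hilbertian.

Suppose not. Then $Y'$ contains a sequence $(u_m)$ equivalent to the basis of $\ell_p$. Represent $Y'$ as a Köthe function space over an atomless probability space, continuously included in $L_1$ [LT, 1.b.14]. Since $L_1$ has cotype 2, we have $\|u_m\|_{L_1}\to0$. By the Kadets–Pełczyński disjointification argument [LT, 1.c.8], we may assume that the $u_m$ are disjoint and normalized.

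Let $(r_i)$ be a Rademacher sequence on this probability space. For fixed $m$, the sequence $(r_iu_m)_i$ is weakly null. For every finite set $J$,
$$\mathbb E_\epsilon\Big\|\sum_{i\in J}\epsilon_ir_iu_m\Big\|\ge\Big\||u_m|\;\mathbb E_\epsilon\Big|\sum_{i\in J}\epsilon_ir_i\Big|\Big\|\ge\sqrt{|J|/2}.$$

If $|Q_A(r_iu_m)|\le\eta$ for infinitely many $i$, pass to a subsequence that is almost a block sequence of $(E_n)$. Along it, the left side is at most $K(|J|^{1/p}+\eta|J|^{1/2})$, with $K$ independent of $m$. So $\eta\ge1/(K\sqrt2)$.

We can therefore choose $i(m)$ with $\inf_m|Q_A(r_{i(m)}u_m)|>0$. By disjointness, $(r_{i(m)}u_m)$ is equivalent to the basis of $\ell_p$. This contradicts Pitt's theorem and proves part 1.

### 5.3. Continuum many spaces

If $A\setminus B$ is finite, then (14) gives $Y_A\cong Y_{A\cap B}$, which is complemented in $Y_B$.

For the converse, first observe that every operator $U:Y_A\to Y_B$ induces an operator $\bar U:\mathcal H_A\to\mathcal H_B$ such that $Q_BU-\bar UQ_A$ is compact. Indeed, $Q_BU$ is compact on $\ker Q_A$ by Pitt's theorem. Write this restriction as an absolutely convergent series of finite-rank operators. Extend each term by Maurey's theorem, keeping its range. The sum is a compact operator $K$ on $Y_A$ such that $Q_BU-K$ vanishes on $\ker Q_A$, and so factors through $Q_A$.

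Now suppose $U:Y_A\to Y_B$ and $V:Y_B\to Y_A$ satisfy $VU=I$, and that $A\setminus B$ is infinite. Since $Q_A$ is onto, $\bar V\bar U-I$ is compact.

Let $n\in A\setminus B$. Write $\pi_n$ for the $n$-th coordinate projections, and $\Gamma_n$ for the projection of $\mathcal H_B$ onto the coordinates $m>n$. For those $m$ we have $d_m\ge\dim H_n$. Applying (c) in each coordinate gives $S_n:H_n\to Y_B$ with
$$Q_BS_n=\Gamma_n\bar U|_{H_n},\qquad\|S_n\|\le C\|\bar U\| .$$
The operators $R_n=\pi_nVS_n:H_n\to E_n$ are uniformly bounded. Since $\|\pi_nK\|\to0$ for every compact operator $K$ into $\mathcal H_A$,
$$Q_nR_n=I_{H_n}-\pi_n\bar V(I-\Gamma_n)\bar U|_{H_n}+o(1)$$
in operator norm, as $n\to\infty$ in $A\setminus B$.

The middle operator has bounded norm. Because $n\notin B$, its rank is at most $\sum_{m<n}\dim H_m\le\dim H_n/n$. Hence $\operatorname{tr}(Q_nR_n)/\dim H_n\to1$, contradicting (d). This proves part 2.

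## 6. Uniform structure

We use almost Lipschitz sections, in the spirit of Kalton [K], and glue across scales by Ribe's method [Ri].

Say that a positively homogeneous map $f$ *has error $\varepsilon$* if
$$\|f(x)-f(y)\|\le C\|x-y\|+C\varepsilon(\|x\|+\|y\|).$$
For $\varepsilon\le1$, this property is preserved by sums, compositions and $\ell_r$-sums, after changing $C$. If $f$ is bounded by $C$ on the unit sphere and satisfies $\|f(x)-f(y)\|\le C\|x-y\|+\varepsilon$ there, then its homogeneous extension has error $\varepsilon$.

**Lemma 7.** *Let $\varepsilon\in(0,1)$. If $\delta$ is small enough in terms of $p$ and $\varepsilon$, then for every block in Proposition 2, the maps $Q:E\to H$ and $E^*\to E^*/Q^*H$ have continuous, positively homogeneous right inverses with error $\varepsilon$.*

*Proof.* Given $h\in H$, choose $x\in E$ with $Qx=h$ and $\|x\|_p\le C|h|$, and put $u=Tx$. By (b),
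$$h=u+w,\qquad\|u\|_p\le C|h|,\qquad\|w\|_2\le C\delta|h|. \tag{15}$$
Pairing with $h$ shows that for every $f\in L_2(\Omega)$,
$$|Qf|\le C\|f\|_q+C\delta\|f\|_2. \tag{16}$$

Let $\phi(t)=\max(-\lambda,\min(t,\lambda))$. We take $\lambda$ large and then $\delta$ small. For either quotient map, let $m$ select the preimage of least norm. This selection is continuous, because $E$ and $E^*$ are finite dimensional and strictly convex. We define the right inverses on unit spheres and extend them homogeneously.

*The first map.* Put
$$s(h)=P\phi(h)+m\big(h-Q\phi(h)\big),$$
so that $Qs(h)=h$. For $h,h'$ in the unit ball, apply (15) to $h-h'$. Pointwise, $|\phi(h)-\phi(h')|\le|u|+\min(|w|,2\lambda)$. Hence
$$\|\phi(h)-\phi(h')\|_p\le C|h-h'|+C\lambda^{1-2/p}\delta^{2/p}.$$
Applying (15) to $h$ gives $\|h-\phi(h)\|_2\le C\lambda^{-\kappa}+C\delta$. So the second term of $s(h)$ is uniformly small, and $s$ has error $\varepsilon$.

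*The second map.* Identify $E^*$ with $E$ through the inner product. By (a), its norm is equivalent to the $L_q$ norm. The map $Q^*$ becomes the inclusion of $H$, and by (c) the $E^*$ norm on $H$ is equivalent to $|\cdot|$. Put
$$s(\zeta)=m(\zeta)-Q\phi(m(\zeta)).$$
This is a right inverse, and it is bounded on the sphere by (16).

For unit vectors $\zeta,\zeta'$, write $y=m(\zeta)$ and $m(\zeta')=y+h+e$, where $\|e\|=\|\zeta-\zeta'\|$, $h\in H$ and $\|h\|_2\le C$. Then
$$s(\zeta')-s(\zeta)=e-Q\big[\phi(y+h+e)-\phi(y+h)\big]-Q\big[\phi(y+h)-\phi(y)-h\big].$$
The first bracket has $L_q$ norm at most $C\|e\|$ and $L_2$ norm at most $2\lambda$. The second is pointwise no larger than $h$ in absolute value, and it vanishes outside a set of measure $C\lambda^{-q}$. So its $L_q$ norm is at most $C\lambda^{q/2-1}$. By (16),
$$\|s(\zeta')-s(\zeta)\|\le C\|\zeta-\zeta'\|+C(\lambda^{q/2-1}+\lambda\delta).\qquad∎$$

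*Proof of part 3.* Relabel $A$ increasingly as $\mathbb N$. We treat two cases together:

* $Y=Y_A$, $\;r=p$, $\;F_n=E_n$ and $Z_n=E_n\cap\ker Q_n$;
* $Y=Y_A^*$, $\;r=q$, $\;F_n=E_n^*$ and $Z_n=E_n^*/H_n$.

Let $s_n$ be the section from Lemma 7, which has error $e^{-2n}$. Define a homeomorphism $\Theta_n:Z_n\oplus H_n\to F_n$ by $\Theta_n(z,h)=z+s_n(h)$ in the first case, and by $\Theta_n(z,h)=s_n(z)+h$ in the second.

*Step 1: tails.* Take all sums over $n>N$. The map $\bigoplus\Theta_n$ gives bijections
$$\Big(\sum Z_n\Big)_r\oplus\Big(\sum H_n\Big)_r\to\Big(\sum F_n\Big)_r,\qquad\Big(\sum Z_n\Big)_r\oplus\Big(\sum H_n\Big)_2\to Y_{>N}. \tag{17}$$
Both maps and their inverses have error $e^{-2N}$.

This is immediate for the first map. For the second, $\bigoplus s_n$ is a right inverse with error $e^{-2N}$ of the quotient map in
$$0\to\ker Q_A\cap(Y_A)_{>N}\to(Y_A)_{>N}\to\Big(\sum H_n\Big)_2\to0,$$
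or of the quotient map in the dual sequence. In the first case this uses $\|\cdot\|_{\ell_p}\le\|\cdot\|_{\ell_2}$. In the second it uses that the norm of $Y_A^*$ is dominated by that of $(\sum E_n^*)_q$.

Now put
$$U=Y\oplus\Big(\sum_nH_n\Big)_r,\qquad V=\Big(\sum_nF_n\Big)_r\oplus\Big(\sum_nH_n\Big)_2 .$$
Both spaces have unconditional decompositions into the blocks $B_n=F_n\oplus H_n$.

Identify $B_n$ with $Z_n\oplus H_n\oplus H_n$ through $\Theta_n$. Let $f_{n,t}:B_n\to B_n$ rotate the two copies of $H_n$ by the angle $t$. Then $f_{n,0}=I$, while $f_{n,\pi/2}$ exchanges the two copies up to a sign. By (17),
$$f^N=\bigoplus_{n>N}f_{n,\pi/2}:U_{>N}\to V_{>N}$$
is a bijection with error $e^{-2N}$ in both directions.

*Step 2: heads.* The finite-dimensional spaces $U_{\le N}$ and $V_{\le N}$ are uniformly isomorphic to uniformly complemented subspaces of $L_r$. By Pełczyński's theorem there are isomorphisms
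$$L_N:U_{\le N}\oplus\ell_r\to V_{\le N}\oplus\ell_r,\qquad\|L_N^{\pm1}\|\le C.$$
Adding a spare copy of $\ell_r$, define
$$\Phi_N=L_N\oplus f^N\oplus I:\ U\oplus\ell_r\oplus\ell_r\to V\oplus\ell_r\oplus\ell_r .$$
By (14) and Pełczyński's theorem, the domain is isomorphic to $Y$ and the range to $\ell_r\oplus\ell_2$.

*Step 3: a path from $\Phi_N$ to $\Phi_{N+1}$.* First move the angle in the block $B_{N+1}$ from $\pi/2$ to $0$. On $W=U_{\le N+1}\oplus\ell_r$, the map is now the linear isomorphism $L_N\oplus I$. Write it as $L_{N+1}g$, where $g$ is an automorphism of $W$ with $\|g^{\pm1}\|\le C$.

Let $O_t$ be the rotation by $t$ on $W\oplus W$. The path
$$(g\oplus I)\,O_t\,(g^{-1}\oplus I)\,O_{-t},\qquad0\le t\le\pi/2,$$
joins $I$ to $g\oplus g^{-1}$. The path and its inverses are bounded by $C$ and are $C$-Lipschitz in $t$.

Identify the spare $\ell_r$ with $\ell_r(W)$, with a constant independent of $N$. Applying such paths to pairs of coordinates, we join $g\oplus I\oplus I\oplus\cdots$ to
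$$g\oplus(g^{-1}\oplus g)\oplus\cdots=(g\oplus g^{-1})\oplus(g\oplus g^{-1})\oplus\cdots,$$
and then to the identity. Composing with $L_{N+1}\oplus I$ and keeping $f^{N+1}$ on the tail brings us to $\Phi_{N+1}$.

We now have positively homogeneous bijections $\Phi_t$, $t\ge0$, with $\|\Phi_tu\|\approx\|u\|$. For $u,u'$ in the unit ball and $|t-t'|\le1$,
$$\|\Phi_tu-\Phi_{t'}u'\|\le C\big(\|u-u'\|+|t-t'|\big)+Ce^{-2t}, \tag{18}$$
and the inverses satisfy the same estimate.

Moreover, $(t,u)\mapsto\Phi_t^{\pm1}u$ is uniformly continuous on bounded sets. Indeed, for $t\le N$, the map $\Phi_t$ is the direct sum of $f^N$ and a map built from finitely many continuous finite-dimensional maps and Lipschitz paths of operators. The error of $f^N$ is arbitrarily small for large $N$.

*Step 4: gluing.* Put $\Psi(0)=0$ and
$$\Psi(u)=\|u\|\,\frac{\Phi_tu}{\|\Phi_tu\|},\qquad t=\log(1+\|u\|).$$
This is a norm-preserving bijection. Its inverse is given by the same formula with $\Phi_t^{-1}$. Both maps are uniformly continuous on bounded sets.

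If $\|u\|=R\ge2$ and $\|u-u'\|\le1$, then the corresponding values of $t$ differ by at most $C\|u-u'\|/R$. By (18) and homogeneity,
$$\|\Psi(u)-\Psi(u')\|\le C\|u-u'\|+C/R .$$
Hence $\Psi$ is uniformly continuous, and so is $\Psi^{-1}$ by the same argument. This completes the proof of Theorem 1. ∎

## References

* [AK] F. Albiac, N. Kalton, *Topics in Banach Space Theory*, 2nd ed., Springer, 2016.
* [BRS] J. Bourgain, H. Rosenthal, G. Schechtman, An ordinal $L^p$-index for Banach spaces, with application to complemented subspaces of $L^p$, *Ann. of Math.* 114 (1981).
* [GLZ] G. Godefroy, G. Lancien, V. Zizler, The non-linear geometry of Banach spaces after Nigel Kalton, *Rocky Mountain J. Math.* 44 (2014); arXiv:1207.2958.
* [HOS] R. Haydon, E. Odell, Th. Schlumprecht, Small subspaces of $L_p$, *Ann. of Math.* 173 (2011); arXiv:0711.3919.
* [JLS] W. Johnson, J. Lindenstrauss, G. Schechtman, Banach spaces determined by their uniform structures, *Geom. Funct. Anal.* 6 (1996).
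* [JO] W. Johnson, E. Odell, Subspaces and quotients of $\ell_p\oplus\ell_2$ and $X_p$, *Acta Math.* 147 (1981).
* [JRZ] W. Johnson, H. Rosenthal, M. Zippin, On bases, finite dimensional decompositions and weaker structures in Banach spaces, *Israel J. Math.* 9 (1971).
* [K] N. Kalton, Examples of uniformly homeomorphic Banach spaces, *Israel J. Math.* 194 (2013).
* [KMS] K. Konstantos, P. Motakis, Th. Speckhofer, Bourgain–Rosenthal–Schechtman spaces in rearrangement-invariant and Hardy spaces, arXiv:2610.13833.
* [KR] N. Kalton, N. Randrianarivony, The coarse Lipschitz geometry of $\ell_p\oplus\ell_q$, *Math. Ann.* 341 (2008).
* [LT] J. Lindenstrauss, L. Tzafriri, *Classical Banach Spaces II*, Springer, 1979.
* [R] H. Rosenthal, On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables, *Israel J. Math.* 8 (1970).
* [Ri] M. Ribe, Existence of separable uniformly homeomorphic nonisomorphic Banach spaces, *Israel J. Math.* 48 (1984).
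* [S] G. Schechtman, Examples of $\mathcal L_p$ spaces $(1<p\ne2<\infty)$, *Israel J. Math.* 22 (1975).
* [St] E. Stein, *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*, Princeton University Press, 1970.
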